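\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prob}{Order Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\renewcommand{\labelenumi}{\theenumi.}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\lek}{\leq_L^{\kk}}
\newcommand{\lels}{\leq_{LS}}

\begin{document}

\title{The Kazhdan-Lusztig Order is NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The nonzero coefficients $\mu(x,w)$ generate a preorder $\leq_L$ on
  $S_n$, which describes the inclusions among primitive ideals of
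  $U(\mathfrak{sl}_n)$.  We prove that it is NP-hard to decide whether
  $x\leq_L w$.  We also give counterexamples to the two natural
  descriptions of this order.  The first, in $S_{332}$, shows that it
  is not generated by the Lascoux-Sch\"utzenberger edges.  The second,
  in $S_{1105}$, shows that it is not the closure order on orbital
  varieties.  The proofs rest on placing an arbitrary acyclic quiver
  inside a Schubert variety.  They use no computer calculations.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Kazhdan and Lusztig \cite{KL} build the irreducible representations of
$S_n$ from a graph whose edges are labeled by the leading coefficients
$\mu(x,w)$ of the Kazhdan-Lusztig (KL) polynomials.  Draw an arrow
from $w$ to $x$ when one of $\mu(x,w)$, $\mu(w,x)$ is nonzero and $x$
has a left descent that $w$ lacks.  We write $x\leq_L w$ if there is a
directed path from $w$ to $x$.  This is the \textit{KL order}.  Its
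equivalence classes are the left cells, which are given by the
Robinson-Schensted correspondence.  If $L_w$ is the simple
$\mathfrak{sl}_n$-module of highest weight $-w\rho-\rho$, then work of
Joseph \cite{Jo} and Vogan \cite{Vo}, together with the KL conjecture
(now a theorem), gives
\[
  x\leq_L w \quad\Longleftrightarrow\quad \Ann L_w\subseteq \Ann L_x .
\]

The labels of the graph are known to be complicated.  McLarnan and
Warrington \cite{MW} showed that they can exceed $1$, and Goertzen,
Lacabanne, Tubbenhauer and Vaz \cite{GLTV} showed that they can be
exponentially large.  The order remembers only which vertices can be
reached from which.  So these results leave untouched the following
problem, which is as old as the graph.

\begin{prob}
  Give a combinatorial or geometric criterion for $x\leq_L w$ in $S_n$.
\end{prob}

There are two natural candidates.  The first follows the recipe of
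Lascoux and Sch\"utzenberger (see \cite{GM,MW}) of starting from the
weak order and applying Knuth transformations.  Let $\lels$ be the
smallest preorder on $S_n$ such that
\begin{itemize}
\item $sw\lels w$ whenever $s$ is an adjacent transposition and $sw>w$;
\item $x\lels w$ whenever $x$ and $w$ lie in the same left cell;
\item $x\lels w$ implies $x^*\lels w^*$ whenever $*$ is an elementary
  Knuth transformation, acting on positions, that is defined on both.
\end{itemize}
This preorder is contained in $\leq_L$.  The second candidate is
inclusion among the closures $\cV_w$ of orbital varieties, which are
also indexed by left cells.  We recall their definition in
Section~\ref{sec:geom}.  Our theorem says that both candidates are
wrong, and that no efficient criterion should be expected.

\begin{thm}\label{thm:main}
  The KL order has the following properties.
  \begin{enumerate}
  \item Given $x,w\in S_n$ in one-line notation, it is NP-hard, under
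    polynomial-time many-one reductions, to decide whether $x\leq_L w$.
  \item There are $x,w\in S_{332}$ with $x\leq_L w$ and $x\not\lels w$.
  \item There are $x,w\in S_{1105}$ with $\cV_x\subseteq\cV_w$ and
    $x\not\leq_L w$.
  \end{enumerate}
\end{thm}

The first part rules out more than fast algorithms.

\begin{cor}
  Unless $\mathrm{P}=\mathrm{NP}$, inclusion of primitive ideals of
  $U(\mathfrak{sl}_n)$ cannot be tested in polynomial time.  Unless
  $\mathrm{NP}=\mathrm{coNP}$, there is no complete system of
  obstructions to inclusion that can be written down and checked in
  polynomial time.
\end{cor}

Melnikov \cite{Me} and Ta\c{s}k\i n \cite{Ta} compared $\leq_L$ with
the closure order and with combinatorial orders on tableaux.  In small
rank, $\leq_L$ agrees with both candidates above.  Williamson
\cite{Wi1} found a simple highest weight module for
$\mathfrak{sl}_{12}$ with reducible associated variety.  His example
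concerns two cells of the same shape, which are incomparable in both
orders.  We know of no earlier hardness result for $\leq_L$, and of no
earlier pair separating it from either candidate.

The three parts come from one construction, which makes $\leq_L$
decide whether a generic representation of a quiver has a
subrepresentation of given dimension.  It has several precedents.
Zelevinsky \cite{Ze} placed quivers of type $A$ inside Schubert
varieties, and Fomin, Igusa and Lee \cite{FIL} proved a universality
theorem of a related kind for quiver mutation.  Computing a
multiplicity from the Euler class of a smooth fiber is Williamson's
method \cite{Wi2}.  Lemma~\ref{lem:pad} is close in spirit to the
embedding of Bruhat intervals in cells by Lanini and McNamara
\cite{LM}.  Parts 2 and 3 exploit the singularity of Kashiwara and
Saito \cite{KS}.

Section~\ref{sec:prelim} fixes notation and reduces questions about
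$\leq_L$ to questions about raising operators.
Section~\ref{sec:quiver} gives the construction.  The three parts of
Theorem~\ref{thm:main} are proved in Sections~\ref{sec:np},
\ref{sec:ls} and \ref{sec:geom}.

\section{Preliminaries}
\label{sec:prelim}

All varieties are complex.  Let $\kk$ be a field.  It has
characteristic $0$ except in Section~\ref{sec:ls}.  Let
$P^\kk_{x,w}$ be the total dimension of the stalk at $x$ of the
indecomposable parity sheaf \cite{JMW}, with coefficients in $\kk$, on
the Schubert variety of $w$.  In characteristic $0$ this is the value
of the KL polynomial at $1$.  The elements
$C_w=\sum_x P^\kk_{x,w}\,x$ form a basis of $\mathbb{Q}S_n$.

We say that a basis element \textit{occurs} in a vector if its
coefficient there is nonzero, and that it occurs in a set if it occurs
in some member.  Write $x\lek w$ if $C_x$ occurs in
$\mathbb{Q}S_n\cdot C_w$.  In characteristic $0$ this is the order
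$\leq_L$.  Let $g_j(w)$ be the largest size of a union of $j$
decreasing subsequences of $w$.

\begin{prop}\label{prop:kl}
  The following hold for every $\kk$.
  \begin{enumerate}
  \item The basis $\{C_w\}$ is unitriangular for the Bruhat order and
    has nonnegative structure constants.  If $s$ is a left (resp.,
    right) descent of $w$, then $sC_w=C_w$ (resp., $C_ws=C_w$).
  \item If $x,w$ lie in a standard parabolic subgroup $S'$ and $u$ is
    shortest in $uS'$, then $P^\kk_{ux,uw}=P^\kk_{x,w}$.
  \item If $x\lek w$, then $g_j(x)\geq g_j(w)$ for all $j$.
  \item If $x\lels w$, then $x\lek w$.
  \end{enumerate}
\end{prop}

For the first two properties, see \cite{JW,Je1}.  The third says, by
Greene's theorem, that the cell order respects dominance of shapes; see
\cite{Ge} in characteristic $0$ and \cite{Je2} in general.  For the
fourth, $C_{sw}$ occurs in $C_sC_w$ when $sw>w$.  Moreover, the left
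cells do not depend on $\kk$, and Knuth transformations on positions
preserve $\lek$ \cite[Section 4]{Je1}.

It is convenient to index permutations by matrices.  Let $A$ be a
matrix of nonnegative integers with $m$ rows and entry sum $N$.  Cut
the values $1,\dots,N$ into consecutive blocks according to the row
sums, and the positions according to the column sums.  Let
$w_A\in S_N$ be the longest permutation for which exactly $A_{ij}$
positions of block $j$ carry values in block $i$.  A pair of partial
flags $(R,K)$ in $\C^N$ has \textit{type} $A$ if
\[
  \dim (R_i\cap K_j)=\sum_{i'\leq i,\ j'\leq j}A_{i'j'}
  \quad\text{for all } i,j.
\]
For matrices with the same row and column sums, we write $B\leq A$ if
$w_B\leq w_A$.  This means that each of the partial sums above is at
least as large for $B$ as for $A$.  For such matrices we set
\[
  f_A(B)=P^\kk_{w_B,w_A},
\]
and we set $f_A(B)=0$ otherwise.  Fix $m$ and the column sums.  The
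$f_A$ form a basis of the functions on the resulting set of matrices.
Note that the coefficient of $f_B$ in a function depends only on its
values at the matrices $B'\geq B$.

The algebra $U=U(\mathfrak{gl}_m)=U^-U^0U^+$ acts on these functions.
Writing $\epsilon_{ij}$ for the matrix units, the generators of $U^+$ act by
\begin{equation}\label{eq:E}
  (E_if)(B)=\sum_j B_{ij}\,f(B-\epsilon_{ij}+\epsilon_{i+1,j}).
\end{equation}
The generators $F_i$ of $U^-$ act by the same formula with $i$ and
$i+1$ exchanged.  The weight of $f_A$ is its vector of row sums.  If
$f_A$ is identified with $C_{w_A}$, this is the usual action of the
Schur algebra, and $U$ surjects onto that algebra.  On each weight
space, $E_i$ and $F_i$ are positive multiples of left multiplication by
the sum of a parabolic subgroup.  Hence
Proposition~\ref{prop:kl}.1 shows that their matrices in the basis
$\{f_A\}$ are nonnegative, and that
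\begin{equation}\label{eq:schur}
  w_B\lek w_A \quad\Longleftrightarrow\quad f_B \text{ occurs in } Uf_A .
\end{equation}

The difficulty with \eqref{eq:schur} is that $U$ is large.  Our first
lemma replaces it by $U^+$.

\begin{lem}\label{lem:pad}
  Let $A$ and $B$ have $m$ rows, the same column sums, and entry sum
  $N$.  Let $\Lambda$ be the $m\times m$ diagonal matrix with entries
  $\Lambda_i=(N+1)(m+1-i)$, and let $(\Lambda|A)$ denote $A$ with
  $\Lambda$ adjoined on the left.  Then
  \[
    w_{(\Lambda|B)}\lek w_{(\Lambda|A)}
    \quad\Longleftrightarrow\quad f_B \text{ occurs in } U^+f_A .
  \]
\end{lem}

\begin{proof}
  Let $\cT$ be the set of matrices $(X|Y)$ with the column sums of
  $(\Lambda|A)$ and with $X$ upper triangular.  This is a lower ideal,
  and its members with $X=\Lambda$ form an upper ideal of $\cT$.  By
  \eqref{eq:E}, the functions supported on $\cT$ are stable under $U^+$,
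  and on them the restriction $f\mapsto f(\Lambda|\,\cdot\,)$ commutes
  with $U^+$.  The restriction kills $f_{(X|Y)}$ if $X\neq\Lambda$.  It
  sends $f_{(\Lambda|Y)}$ to $f_Y$, by Proposition~\ref{prop:kl}.2.  So
  $f_B$ occurs in $U^+f_A$ if and only if $f_{(\Lambda|B)}$ occurs in
  $U^+f_{(\Lambda|A)}$.

  By \eqref{eq:schur}, it remains to show that $f_{(\Lambda|B)}$ cannot
  occur in $uf_G$ for any matrix $G$ and any nonempty monomial $u$ in
  the $F_i$.  We claim that $g_j(w_{(\Lambda|B)})$ is at most the sum
  of the first $j$ rows of $(\Lambda|B)$.  A decreasing subsequence
  meets at most one of the blocks of positions belonging to $\Lambda$.
  If it meets the $i$-th, then its values lie in the first $i$ rows.
  So $j$ subsequences that meet all of the first $j$ blocks obey the
  claimed bound.  Any other $j$ subsequences contain at most
  $\Lambda_1+\dots+\Lambda_j-(N+1)+N$ entries.  This proves the claim.

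  If $f_{(\Lambda|B)}$ occurred in $uf_G$, then for some $j$ the first
  $j$ rows of $G$ would have a larger sum than those of $(\Lambda|B)$.
  Each row of $G$ gives a decreasing subsequence of $w_G$, so
  $g_j(w_G)>g_j(w_{(\Lambda|B)})$.  But $w_{(\Lambda|B)}\lek w_G$, which
  contradicts Proposition~\ref{prop:kl}.3.
\end{proof}

\section{Quivers in Schubert Varieties}
\label{sec:quiver}

Let $H$ be a quiver without multiple arrows whose vertices carry two
total orders $<_1$ and $<_2$.  Write $c'\prec c$ if $c'$ precedes $c$
in both.  A \textit{cut} is a pair $(I,J)$ of initial segments of $<_1$
and $<_2$, respectively.  It \textit{separates} $c'$ from $c$ if
$c'\in I\cap J$ and $c\notin I\cup J$.  It is \textit{clean} if it
separates the two ends of no arrow.

\begin{dfn}
  The quiver $H$ is \textit{drawn} if
  \begin{itemize}
  \item[(D1)] for every arrow $c\to c'$, the vertex $c$ covers $c'$ in
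    the order $\prec$;
  \item[(D2)] every other pair $c'\prec c$ is separated by a clean cut.
  \end{itemize}
\end{dfn}

Every quiver $\Gamma$ without oriented cycles can be drawn after one
subdivision.  Number its vertices so that each arrow $b\to a$ has
$a<b$, and replace each such arrow by $b\to e\to a$.  We call the
vertices of $\Gamma$ \textit{old} and the vertices $e$ \textit{new}.
We may also give any vertex $c$ a \textit{tail}, that is, one further
vertex $c^\flat$ with an arrow $c\to c^\flat$.  Assign to each vertex
an interval $[l_c,r_c)$ with integer endpoints as follows.
\begin{itemize}
\item The old vertices get disjoint intervals, in increasing order.
\item For $b\to e\to a$ we take $l_a<l_e<r_a$ and $l_b<r_e<r_b$.  Two
  new vertices with the same $a$, or with the same $b$, get strictly
  nested intervals.
\item All of these endpoints are at least $4$ apart.
\item The tail $c^\flat$ gets $[l_c-1,l_c)$.
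\end{itemize}
We allow one variation.  An old vertex $c$ with exactly one entering
and one leaving arrow may be made a \textit{switch}.  Its interval is
then shrunk to length $1$, so that one neighbor ends at $l_c$ and the
other starts at $r_c$.  Neither $c$ nor the second of these neighbors
is given a tail.  Finally, let $<_1$ and $<_2$ order the vertices by
left and right endpoints, respectively.  All this can be done in
polynomial time, with endpoints of polynomial size.

\begin{lem}\label{lem:draw}
  The resulting quiver is drawn.  Each arrow $c\to c'$ has
  $l_c\leq r_{c'}$.
\end{lem}

\begin{proof}
  The last assertion is clear, as is $c'\prec c$ for each arrow.  Call
  $[l_a-1,r_a]$ the \textit{zone} of the old vertex $a$.  Consider
  $b\to e\to a$.  A vertex between $a$ and $e$ would start in the zone
  of $a$.  It would be a new vertex, nested with $e$, or a tail ending
  before $r_a$.  A vertex between $e$ and $b$ would end in the zone of
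  $b$.  It would be a new vertex, nested with $e$, or a tail starting
  after $l_b$.  None of these is possible.  A tail is adjacent to its
  vertex in $<_1$.  This proves (D1).

  Let $c'\prec c$ be a pair not joined by an arrow.  A cut for which
  neither $I$ nor $J$ stops in the middle of a zone is clean.  Some
  such cut separates $c'$ from $c$, unless their left endpoints or
  their right endpoints share a zone, say that of $a$.  In that event,
  either $c'$ is a tail in this zone, or $c'$ is a new vertex ending in
  this zone and $c$ is a tail there.  In both cases $r_{c'}$ and $l_c$
  lie in the zone, with $r_{c'}<r_a$ and $l_c>l_a$.

  Let $J$ consist of the vertices that end no later than $c'$.  Let $I$
  end with the last vertex before $c$ in $<_1$ that is not a tail.
  This cut separates $c'$ from $c$.  It splits no zone other than that
  of $a$, it has $a\in I\setminus J$, and $I$ contains each tail
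  together with its vertex.  So it is clean.
\end{proof}

Now let $H$ be any drawn quiver.  Attach to each vertex a pair of
integers $(d_c,s_c)$ with $0\leq s_c\leq d_c$, and a vector space $D_c$
of dimension $d_c$.  For a set $I$ of vertices let
$D_I=\bigoplus_{c\in I}D_c$, and let $D$ be the sum of all the $D_c$.
Put
\[
  \fn=\bigoplus_{c'\prec c}\Hom(D_{c'},D_c),\qquad
  V=\bigoplus_{c\to c'}\Hom(D_{c'},D_c)\subseteq\fn .
\]
Given subspaces $S_c\subseteq D_c$ of dimensions $s_c$, put
\[
  W_S=\bigoplus_{c\to c'}\Hom(D_{c'}/S_{c'},S_c)\subseteq V .
\]
Declare each vertex to be either \textit{free} or \textit{fixed}, and
choose $S_c$ once and for all at the fixed vertices.  The $W_S$ then
form a vector bundle $W$ over
\[
  Z=\prod_{c\text{ free}}\Gr(s_c,D_c).
\]
Let $\pi\colon W\to\fn$ be the natural proper map and $X$ its image.
Each nonempty fiber of $\pi$ is a product of Grassmannians, since the
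conditions on $S_c$ say that it lies between two given subspaces.

An element $g\in V^*$ is a representation of $H$.  It gives a section
of $W^*$ that vanishes exactly where $(S_c)$ is a subrepresentation.
These sections generate $W^*$.  So, for generic $g$, the
subrepresentations form a smooth variety whose class is the Euler class
$e(W^*)$.  In characteristic $0$, this class is nonzero if and only if
the variety is nonempty.

To pass to permutations we define two flags in $D$.  The row flag $R$
has two steps for each vertex $c$, taken in the order $<_2$.  They are
$D_{\{<_2c\}}\oplus S_c$ and $D_{\{\leq_2c\}}$ if $c$ is fixed.  Both
are $D_{\{\leq_2c\}}$ if $c$ is free.  For $\varphi\in\fn$, the column
flag $K(\varphi)$ consists of the spaces $(1+\varphi)D_I$, where $I$
runs over the initial segments of $<_1$.  The \textit{type} of
$\varphi$ is that of $(R,K(\varphi))$.  Let $O$ be the type of $0$ and
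$A$ the type of a generic point of $X$.

The map $\varphi\mapsto K(\varphi)$ identifies $\fn$ with the opposite
Schubert cell through $K(0)$.  So the types that arise are exactly the
$B\geq O$.  The matrix $A$ is also the type of a generic point of a
single coordinate subspace $W_S$, and is determined by the ranks of
submatrices of $1+\varphi$.  The nonzero entries of these submatrices
are independent variables, apart from at most one $1$ in each row.
Each rank is therefore the size of a maximum matching, and $A$ can be
computed in polynomial time.

\begin{prop}\label{prop:embed}
  The Euler characteristic of $\pi^{-1}(\varphi)$ depends only on the
  type $B$ of $\varphi$.  Call it $\chi(B)$.  On the set of matrices
  $B\geq O$, the following hold.
  \begin{enumerate}
  \item $\chi=\sum_{B\geq O}\kappa_Bf_B$, where the $\kappa_B$ are
    nonnegative integers and $\kappa_A>0$.
  \item $\kappa_O$ is the rank of multiplication by $e(W^*)$ on
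    $H^*(Z;\kk)$.
  \item If $\pi$ is small and birational onto $X$, then $\chi=f_A$.
  \item If a fixed vertex $c$, with rows $i$ and $i+1$, is made free,
    then $\chi$ is replaced by $E_i^{d_c-s_c}\chi/(d_c-s_c)!$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $P$ be the stabilizer of $R$.  In the variety of column flags,
  let $\Omega$ be the open union of the $P$-orbits of types $B\geq O$.
  Then $\fn$ is a normal slice to the orbit of $K(0)$, and the action
  map $P\times\fn\to\Omega$ is smooth and surjective.  For $S\in Z$,
  define $Y_S\subseteq\Omega$ by the conditions
  \begin{equation}\label{eq:rank}
    \dim(K_I\cap T)\geq\dim(D_I\cap T)
  \end{equation}
  for the following pairs $(I,T)$:
  \begin{itemize}
  \item[(a)] $T=D_J$, where $(I,J)$ is a clean cut;
  \item[(b)] $T=D_{\{<_2c\}}\oplus S_c$ and $I=\{<_1c\}$ or
    $\{\leq_1c\}$, for some vertex $c$.
  \end{itemize}
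  We claim that $Y_S\cap\fn=W_S$.

  Choose decompositions $D_c=S_c\oplus Q_c$, and write $\varphi$ in
  blocks accordingly.  Call the blocks $Q_{c'}\to S_c$ with $c\to c'$
  \textit{allowed}.  Two allowed blocks never compose.  Say that
  $(I,T)$ \textit{sees} a block if its source lies in both $D_I$ and
  $T$ and its target lies in neither.  Condition \eqref{eq:rank} bounds
  the rank of $1+\varphi$ as a map $D_I\to D/T$.  The square part of
  this map on $D_I/(D_I\cap T)$ is unipotent, and the condition says
  that its Schur complement vanishes.  That is, each block seen by
  $(I,T)$ equals a certain signed sum of products of two or more blocks
  along chains in $\prec$.

  No allowed block is seen.  For (a) this is cleanness.  For (b) at a
  vertex $c_0$, seeing $Q_{c'}\to S_c$ would force
  $c'\prec c_0\prec c$, against (D1).  Hence $W_S\subseteq Y_S$.

  Every other block is seen.  If its two vertices are not joined by an
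  arrow, use (D2).  If its source is $S_{c'}$, use (b) at $c'$ with
  $I=\{\leq_1c'\}$.  If its target is $Q_c$, use (b) at $c$ with
  $I=\{<_1c\}$.  Suppose that $\varphi\in Y_S$ has a nonzero block that
  is not allowed, and choose one whose interval in $\prec$ is minimal.
  Each product in the corresponding equation has a factor that is not
  allowed and has a smaller interval.  So the products vanish, and the
  chosen block is zero.  This contradiction proves the claim.

  Let $Y=\{(S,K):K\in Y_S\}$, with its reduced structure, and let
  $\sigma\colon Y\to\Omega$ be the projection.  It is proper and
  $P$-equivariant, and over $\fn$ it is $\pi$.  Its pullback to
  $P\times\fn$ has source $P\times W$, so $Y$ is smooth and
  irreducible.  The fibers have only even cohomology.  Therefore
  $\sigma_*\kk$ is a parity complex, and it is a sum of even shifts of
  the restrictions to $\Omega$ of the parity sheaves indexed by the
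  $B\geq O$, normalized to have stalks in even degrees
  \cite[Section 2]{JMW}.  Its support is the closure of the orbit of
  type $A$.  Taking dimensions of stalks gives part 1.

  The total multiplicity of the sheaf on the closed orbit is the rank
  of the intersection form on the normal slice \cite[Section 3]{JMW}.
  The fiber over $0$ is the zero section of $W$.  So this is the rank
  of $H^*_Z(W;\kk)\to H^*(Z;\kk)$, which the Thom isomorphism turns
  into multiplication by $\pm e(W^*)$.  This is part 2.  In part 3,
  $\sigma_*\kk$ is a shifted intersection complex, hence
  indecomposable.

  For part 4, let $c$ be free and take a coordinate flag $K$ of type
  $B$.  The diagonal torus acts on $\sigma^{-1}(K)$, so its Euler
  characteristic is a sum over the coordinate subspaces $S_c$.
  Choosing one amounts to moving $d_c-s_c$ of the $d_c$ units in row
  $i$ of $B$ to row $i+1$.  Now compare with \eqref{eq:E}.
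\end{proof}

\section{Proof of Theorem~\ref{thm:main}.1}
\label{sec:np}

The existence of a subrepresentation of one prescribed dimension will
not be enough for hardness.  We need the order to make a choice of
dimension at each switch.  The tool for this is the language of
multisegments, which we now recall.

A \textit{multisegment} $M$ is a formal sum of nonempty intervals
$[l,r)$ with $1\leq l<r\leq m$.  Let $|M|$ be their total length.
Multisegments index the representations of the equioriented quiver of
type $A_{m-1}$.  We order them by inclusion of orbit closures.  Let
$b_M(N)$ be the total dimension of the stalk at $N$ of the intersection
complex of the orbit closure of $M$.  Call a matrix $B$, with rows and
columns labeled by increasing integers, \textit{valid} if $B_{rl}=0$
whenever $r<l$.  It then defines the multisegment
$N(B)=\sum_{l<r}B_{rl}\,[l,r)$.  We use three known facts.
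\begin{itemize}
\item[(M1)] The valid matrices with given row and column sums form a
  lower ideal.  The map $B\mapsto N(B)$ is an isomorphism from it onto
  an upper ideal of multisegments, and $f_A(B)=b_{N(A)}(N(B))$
  \cite{Ze,He}.
\item[(M2)] The span of the $b_M$ is identified with $U^-$, and the
  $b_M$ with its canonical basis at $v=1$ \cite{Lu1}.  The operator
  $(\partial_if)(N)=f(N+[i,i+1))$ is the common specialization of
  Lusztig's maps $r_i$ and ${}_ir$.  The matrices of both maps have
  entries in $\mathbb{N}[v,v^{-1}]$ \cite[14.4.13]{Lu2}.
\item[(M3)] Let $\lambda$ be a partition with $m$ parts, all at least
  $|M|$.  Let $A_\lambda(M)$ be the valid $m\times m$ matrix with
  column sums $\lambda$ and multisegment $M$.  Then
  $b_Mf_{A_\lambda(0)}=f_{A_\lambda(M)}$ \cite{BLM,GL}.
\end{itemize}

\begin{lem}\label{lem:deriv}
  Let $M$, $M'$ and $M''$ be multisegments such that $M$ and $M'+M''$
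  have the same dimension vector.  Suppose that $M''$ is a sum of
  intervals $[i,i+1)$, where no two of the indices $i$ differ by $1$.
  Let $\lambda_i=(|M|+1)(m+1-i)$.  Then $f_{A_\lambda(M')}$ occurs in
  $U^+f_{A_\lambda(M)}$ if and only if $b_{M'}$ occurs in the function
  $N\mapsto b_M(N+M'')$.
\end{lem}

\begin{proof}
  The functions on matrices with column sums $\lambda$ form the module
  $\bigotimes_j\operatorname{Sym}^{\lambda_j}\C^m$.  It contains the
  simple module $V(\lambda)$ once.  By Proposition~\ref{prop:kl}.3 and
  the Robinson-Schensted correspondence, the $f_B$ with
  $g_j(w_B)>\lambda_1+\dots+\lambda_j$ for some $j$ span the
  complementary submodule.  The remaining $f_B$ give a basis of the
  quotient $V(\lambda)$.  By (M3), $f_{A_\lambda(N)}$ maps to
  $b_Nv_\lambda$, where $v_\lambda$ is a highest weight vector.  This
  vector is nonzero if every $\lambda_j-\lambda_{j+1}$ is at least
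  $|N|$.  So we may compute our coefficients in $V(\lambda)$, and they
  are nonnegative there.

  Let $|N|\leq|M|$, let $\tau=\lambda_i-\lambda_{i+1}$, and let
  $\gamma$ be the coefficient of $b_{N'}$ in $\partial_ib_N$.  By
  \cite[3.1.6]{Lu2} and (M2), the coefficient of $b_{N'}v_\lambda$ in
  $E_ib_Nv_\lambda$ is the value at $v=1$ of
  \[
    \frac{v^{\tau}\alpha(v)-v^{-\tau}\beta(v)}{v-v^{-1}},
  \]
  where $\alpha,\beta\in\mathbb{N}[v,v^{-1}]$ do not depend on
  $\lambda$ and $\alpha(1)=\beta(1)=\gamma$.  If $\gamma=0$, this is
  zero.  Otherwise it is $\gamma\tau$ plus a constant.  It is
  nonnegative for $\tau=|M|$, so it is positive for $\tau=|M|+1$.
  Thus, in this range, $E_i$ and $\partial_i$ are nonnegative matrices
  with the same support.

  The $E_i$ with $[i,i+1)$ in $M''$ commute.  So the relevant weight
  space of $U^+$ is spanned by their product, taken with
  multiplicities.  The corresponding product of the $\partial_i$ sends
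  $b_M$ to $b_M(\,\cdot+M'')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.1]
  We reduce from 3-SAT.  Take a formula with three occurrences of
  literals in each clause, and $t\geq3$ occurrences in all.  We build a
  quiver from the following pieces, where primed vertices are new and
  the others are old.
  \begin{itemize}
  \item For each clause, a vertex $u$ with $(d,s)=(3,1)$.
  \item For each occurrence in that clause, a path
    \[
      u\to u'\to c\to v'\to v ,
    \]
    where $u'$ and $c$ have $(d,s)=(2,1)$, and $v'$ and $v$ have
    $(d,s)=(t+1,1)$.  The vertex $c$ is a switch.
  \item For each pair of contradictory occurrences, with last vertices
    $v_1$ and $v_2$, a path
    $v_1\to z'\to z\leftarrow z''\leftarrow v_2$, where $z'$, $z$ and
    $z''$ have $(d,s)=(2,1)$.
  \item A tail with $(d,s)=(t+2,0)$ on every vertex so far, except the
    switches $c$ and the vertices $u'$.
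  \end{itemize}
  Draw this quiver by Lemma~\ref{lem:draw}.  Make every vertex free and
  delete the empty second rows.  Label the row and the column of each
  vertex by the right and the left endpoint of its interval.

  \textit{Step 1: $\pi$ is small and birational.}  A fiber of $\pi$ is
  a product of projective spaces, one for each vertex that is not a
  tail.  If the factor at a vertex has positive dimension, then
  $\varphi$ vanishes on all arrows leaving that vertex.  For a vertex
  with a tail, the factor has dimension at most $t$, and vanishing on
  the tail has codimension $t+2$ in $W$.  For a switch $c$, the factor
  has dimension $1$, and vanishing on $c\to v'$ has codimension $t$.
  For $u'$, the factor has dimension $1$, and $\varphi$ must vanish on
  both $u\to u'$ and $u'\to c$, which has codimension $2$.  All these
  arrows are distinct.  So the fibers of dimension $\delta>0$ fill out
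  a subset of $W$ of codimension greater than $\delta$, as required.
  By Proposition~\ref{prop:embed}.3, $\chi=f_A$.

  For each integer $j$, the cut with $I=\{c:l_c\leq j\}$ and
  $J=\{c:r_c\leq j\}$ is clean, by Lemma~\ref{lem:draw}.  Since
  $J\subseteq I$, condition \eqref{eq:rank} gives $D_J\subseteq K_I$ on
  $X$.  This says that $A$ is valid.  Put $M=N(A)$.

  \textit{Step 2: Making the choices.}  Write $D=D'\oplus D''$, where
  $D''$ consists of the whole space at each tail and one line at each
  switch.  Let $O'$ and $O''$ be the types of $0$ for $D'$ and $D''$.
  Put $M'=N(O')$ and $M''=N(O'')$.  By the spacing of the intervals,
  $M''$ has the form required in Lemma~\ref{lem:deriv}.

  If $\varphi'$ lies in the slice for $D'$ and has type $B$, then
  $\varphi'\oplus0$ has type $B+O''$.  Let $\C^*$ act by scaling $D''$.
  It acts on $\pi^{-1}(\varphi'\oplus0)$.  At a fixed point, the line
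  $S_c$ at each switch is either $D'_c$ or $D''_c$.  We say that the
  switch is \textit{on} or \textit{off}, respectively.  For each
  setting $\omega$ of the switches, consider the data
  $(\dim D'_c,s^\omega_c)$.  Here $s^\omega_c$ is $1$ at a switch that
  is on, $0$ at a switch that is off, and $s_c$ elsewhere.  Let
  $\chi_\omega$ be the function attached to these data.  The fixed
  points with setting $\omega$ form the fiber over $\varphi'$ for these
  data, so
  \[
    f_A(B+O'')=\sum_\omega\chi_\omega(B)\qquad\text{for all } B\geq O'.
  \]
  The left side vanishes unless $B$ is valid.  By (M1) and parts 1 and
  2 of Proposition~\ref{prop:embed}, the coefficient of $b_{M'}$ in
  $b_M(\,\cdot+M'')$ is a sum over $\omega$ of ranks of Euler classes.
  It is nonzero if and only if, for some $\omega$, a generic
  representation on $D'$ has a subrepresentation of dimension
  $s^\omega$.

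  \textit{Step 3: Reading off the formula.}  Take a generic
  representation on $D'$.  The spaces at the switches are now lines,
  and the tails are zero.  Each switch that is off imposes one generic
  linear condition on the line $S_u\subset\C^3$ of its clause.  So
  $S_u$ and the $S_{u'}$ can be chosen exactly when some switch of the
  clause is on.

  A switch that is on forces $S_{v'}$ and $S_v$ to be the images of
  $D'_c$.  If two contradictory occurrences are both on, their lines
  have distinct nonzero images in $D_z=\C^2$, and no $S_z$ exists.
  Suppose this never happens.  Choose $S_z$ to be the image of the
  adjacent occurrence that is on, if there is one, and arbitrarily
  otherwise.  This determines $S_{z'}$ and $S_{z''}$.  For an
  occurrence that is off, the line $S_v\subset\C^{t+1}$ is subject to
  at most $t$ linear conditions.  So it can be chosen, and it
  determines $S_{v'}$.

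  Thus a suitable $\omega$ exists exactly when one can select an
  occurrence from each clause without selecting two contradictory ones.
  This means that the formula is satisfiable.

  \textit{Step 4: The permutations.}  With $\lambda$ as in
  Lemma~\ref{lem:deriv} and $\Lambda$ as in Lemma~\ref{lem:pad}, put
  \[
    x=w_{(\Lambda|A_\lambda(M'))},\qquad w=w_{(\Lambda|A_\lambda(M))}.
  \]
  They have polynomial size and are computed in polynomial time.  By
  the two lemmas and Steps 2 and 3, $x\leq_Lw$ if and only if the
  formula is satisfiable.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}.2}
\label{sec:ls}

Here we need neither switches nor tails.  The idea is that $\lels$ is
valid in every characteristic, while an Euler class need not survive
reduction modulo $p$.

\begin{prop}\label{prop:euler}
  Take a drawn quiver with data $(d_c,s_c)$.  Let $A$ be the generic
  type when all vertices are fixed.  Let $O$, $W$ and $Z$ refer to the
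  case in which all vertices are free.  Then, for every field $\kk$,
  \[
    w_{(\Lambda|O)}\lek w_{(\Lambda|A)}
    \quad\Longleftrightarrow\quad e(W^*)\neq0 \text{ in } H^*(Z;\kk).
  \]
\end{prop}

\begin{proof}
  When all vertices are fixed, $\pi$ is a closed embedding, so
  $\chi=f_A$ by Proposition~\ref{prop:embed}.3.  The weights of $f_O$
  and $f_A$ differ by a combination of the simple roots of odd index.
  The corresponding weight space of $U^+$ is spanned by a single
  product of powers of commuting $E_i$.  By
  Proposition~\ref{prop:embed}.4, this product sends $f_A$ to a nonzero
  rational multiple of the function $\chi$ for the free case, on the
  matrices $B\geq O$.  Now apply Proposition~\ref{prop:embed}.2 and
  Lemma~\ref{lem:pad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.2]
  Let $p$ be a prime.  Let $\Gamma$ have two vertices and two parallel
  arrows, and give all four vertices of its subdivision the data
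  $(p,1)$.  Both $\dim Z$ and the rank of $W$ are $4(p-1)$.  In a
  generic representation all four maps are invertible, and the
  subrepresentations correspond to the $p$ eigenlines of their
  composite around the cycle.  So $e(W^*)$ is $p$ times the class of a
  point.

  Let $x$ and $w$ be the permutations of Proposition~\ref{prop:euler};
  they do not depend on $\kk$.  Then $x\leq_Lw$, but $x\lek w$ fails in
  characteristic $p$.  By Proposition~\ref{prop:kl}.4, $x\not\lels w$.
  For $p=2$ we have $m=N=8$, and the permutations lie in $S_n$ with
  $n=9\cdot36+8=332$.
\end{proof}

For $p=2$, the variety $X$ in this proof is the singularity of
Kashiwara and Saito.  The proof also shows that for every prime $p$,
the left order of the $p$-canonical basis differs from $\leq_L$ in some
$S_n$, although the two have the same cells.

\section{Proof of Theorem~\ref{thm:main}.3}
\label{sec:geom}

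For a matrix $B$, let $T_B$ be the closure of the set of triples
$(R,K,\xi)$ such that $(R,K)$ has type $B$ and the endomorphism $\xi$
satisfies $\xi R_i\subseteq R_{i-1}$ and $\xi K_j\subseteq K_{j-1}$ for
all $i,j$.  For fixed $R$, this is the conormal variety of a Schubert
variety.  Let $\cV_B$ be the closed set obtained from $T_B$ by
forgetting $R$.  For a permutation matrix we write $\cV_w$.  Its fiber
over any one flag $K$ is the closure of the orbital variety of $w$.
The set $\cV_{w_B}$ arises from $\cV_B$ by refining $K$ in all possible
ways.  So we may work with matrices throughout.

Let $\Gamma$ have two arrows $v\to z$ and one arrow $v\to u$.  Its
subdivision consists of the paths
\[
  v\to e_1\to z,\qquad v\to e_2\to z,\qquad v\to e_3\to u .
\]
Give $v$ the data $(3,1)$ and every other vertex $(2,1)$.  Each of the
six arrows contributes a line bundle to $W$.  Let $Z_1$, $W_1$, $X_1$,
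$O_1$ and $A$ refer to the case in which only $u$ is fixed.  Let $Z$,
$W$ and $O$ refer to the case in which all vertices are free.  Then
$\dim Z_1=6$ and $\dim Z=7$.  We will show that
\[
  x=w_{(\Lambda|O)},\qquad w=w_{(\Lambda|A)}
\]
have the required properties.  Here $m=12$ and $N=13$, so
$n=14\cdot78+13=1105$.

In a generic representation $g$, the three arrows leaving the $e_i$ are
invertible, and we use them to identify their ends.  What remains is
three generic linear maps $g_1,g_2,g_3\colon\C^3\to\C^2$.  They define
rational maps $\gamma_i$ from $\PP^2$ to $\PP^1$.  A subrepresentation
is given by a point $y$ of the smooth conic $\det(g_1y,g_2y)=0$, with
$S_u=\gamma_3(y)$.  The map $\gamma_3$ is projection from a point off
the conic.  So for general $S_u$ there are two solutions.

\begin{lem}\label{lem:no}
  We have $x\not\leq_Lw$.
\end{lem}

\begin{proof}
  Let $\chi_1$ and $\chi$ be the functions for the two cases, and let
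  $i$ be the first row of $u$.  Since $e(W_1^*)\neq0$,
  Proposition~\ref{prop:embed} shows that $\chi_1$ is $f_A+f_{O_1}$
  plus a nonnegative combination of basis elements.  It also gives
  $E_i\chi_1=\chi$.  The class $e(W^*)$ is that of a curve, so
  multiplication by it has rank at most $2$.  Thus $f_O$ has
  coefficient at most $2$ in $E_i\chi_1$.

  By \eqref{eq:E}, the function $E_if_{O_1}$ takes the value $2$ at $O$
  and vanishes at every $B>O$.  So it already accounts for a
  coefficient of $2$.  By positivity, $f_O$ does not occur in $E_if_A$.
  As $E_i$ spans the relevant weight space of $U^+$,
  Lemma~\ref{lem:pad} applies.
\end{proof}

Let $R$ be the row flag for the free case.  The $\xi$ with
$(R,K(0),\xi)\in T_O$ form the conormal space to the orbit of $K(0)$,
which we identify with $\fn^*$.

\begin{lem}\label{lem:conormal}
  For generic $\xi\in\fn^*$, there is a choice of $S_u$ whose row flag
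  $R'$ satisfies $(R',K(0),\xi)\in T_A$.
\end{lem}

\begin{proof}
  Let $g$ be the restriction of $\xi$ to $V$.  Choose a point $y$ of
  the conic at which the tangent line passes through $\ker g_3$.  As
  $g$ is generic, all three $\gamma_i$ are defined at $y$.  Fix
  $S_u=\gamma_3(y)$, and let $S\in Z_1$ be the resulting
  subrepresentation.  Let $y_1,y_2,y_3,y_z$ be affine coordinates for
  the lines at $e_1,e_2,e_3,z$.  Near $S$, the six components of the
  section of $W_1^*$ given by $g$ are, up to units,
  \[
    y_1-\gamma_1,\quad y_2-\gamma_2,\quad y_1-y_z,\quad y_2-y_z,\quad
    y_3-\gamma_3,\quad y_3-\gamma_3(y).
  \]
  By tangency, $d\gamma_1-d\gamma_2$ is a nonzero multiple of
  $d\gamma_3$ at $y$.  So the six differentials satisfy a linear
  relation in which every coefficient is nonzero.  This relation is a
  vector $\varphi\in W_S$ with six nonzero components.

  Let $L$ be the stabilizer of $S_u$ in $\prod_cGL(D_c)$.  Rescaling
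  $S_{e_i}$ and a complement of $S_{e_i}$, for $i=1,2,3$, rescales the
  six components of $\varphi$ independently.  So $L\varphi$ is the
  dense orbit in $X_1$.  Now $g$ annihilates $W_S$, and $\varphi$
  annihilates the derivative at $S$ of the section given by $g$.
  Together these say that $g$ annihilates the tangent space of
  $L\varphi$ at $\varphi$.  Hence $\xi$ is conormal to $X_1\subset\fn$
  at $\varphi$, and at each nonzero multiple of $\varphi$.  In the
  limit, $(0,\xi)$ lies in the conormal variety of $X_1$.

  By the proof of Proposition~\ref{prop:embed}, $X_1$ is the
  intersection of the Schubert variety of type $A$ with the normal
  slice $\fn$.  So its conormal variety is the restriction of $T_A$ to
  this slice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.3]
  By Lemma~\ref{lem:no}, it remains to show that
  $\cV_{(\Lambda|O)}\subseteq\cV_{(\Lambda|A)}$.  Take a flag
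  $0=G_0\subset G_1\subset\dots\subset G_m=G$ with steps of sizes
  $\Lambda_i$.  For flags $R$ and $K$ in $D$, define flags in
  $G\oplus D$ by
  \[
    \widetilde R_i=G_i\oplus R_i,\qquad
    \widetilde K=(G_1,\dots,G_m,\,G\oplus K_1,\,G\oplus K_2,\dots).
  \]
  If $(R,K)$ has type $B$, then $(\widetilde R,\widetilde K)$ has type
  $(\Lambda|B)$.  The endomorphisms that lower both of the new flags
  are the matrices
  \[
    \widetilde\xi=\begin{pmatrix}\eta&\theta\\0&\xi\end{pmatrix},
    \qquad \eta G_i\subseteq G_{i-1},\quad \theta R_i\subseteq G_{i-1},
  \]
  in which $\xi$ lowers both $R$ and $K$.

  A generic point of $T_{(\Lambda|O)}$ is conjugate to such a triple
  with $K=K(0)$ and with $\xi\in\fn^*$ generic.  Let $R'$ be given by
  Lemma~\ref{lem:conormal}.  Then $(K,\xi)$ is a limit of pairs
  $(K^k,\xi^k)$ for which $(R',K^k)$ has type $A$ and $\xi^k$ lowers
  both flags.  Since $R'_i\subseteq R_i$ for all $i$, we still have
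  $\theta R'_i\subseteq G_{i-1}$.  So we may keep $\eta$ and $\theta$
  constant along this sequence and obtain points of $T_{(\Lambda|A)}$.
  In the limit, $(\widetilde K,\widetilde\xi)\in\cV_{(\Lambda|A)}$.
  Since $\cV_{(\Lambda|A)}$ is closed and stable under conjugation, the
  inclusion follows.
\end{proof}

\section{Remaining Questions}

We have made no attempt to minimize $n$ in parts 2 and 3 of
Theorem~\ref{thm:main}.  Nearly all of it comes from the matrix
$\Lambda$.  We do not know whether $x\leq_Lw$ always implies
$\cV_x\subseteq\cV_w$.  Nor do we know whether the relation $\leq_L$
lies in NP.  It would if each $\mu(x,w)$ counted objects recognizable
in polynomial time, and our results neither provide such a rule nor
exclude one.

\end{document}
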